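\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\mm}{\mathfrak m}
\renewcommand{\d}{\mathsf d}
\newcommand{\CD}{\mathsf{CD}}
\newcommand{\RCD}{\mathsf{RCD}}
\newcommand{\QCD}{\mathsf{QCD}}
\newcommand{\wQCD}{\mathsf{wQCD}}
\newcommand{\MCP}{\mathsf{MCP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\avg}{\operatorname*{avg}}
\newcommand{\En}{\mathcal E}

\title{Rectifiability and second-order regularity\\ under the Quasi Curvature-Dimension condition}
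\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the rectifiability of $\RCD(K,N)$ spaces survives when both of their defining properties are relaxed. For each $N$ there is $\eps>0$ with the following property. In any $\CD(K,N)$ space, and in any space satisfying E.~Milman's condition $\QCD(Q,K,N)$ with $Q<1+\eps$, the set of points whose cotangent norm is $\eps$-close to a Euclidean one is rectifiable and has unique normed tangent cones almost everywhere. The norms need not be smooth or strictly convex, and nothing is assumed about tangent cones or densities. The Heisenberg group shows that the statement is false for $Q=4$.

For the regime which includes sub-Riemannian spaces we prove a second-order result. On a Monge $\MCP(K,N)$ space with uniformly elliptic norms, the differential in $x$ of $\d^2(x,y)$ has bounded variation in $y$. In particular, the mixed Hessian of the squared distance exists almost everywhere.
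\end{abstract}

\section{Introduction}

The Curvature-Dimension condition $\CD(K,N)$ of Lott--Villani \cite{LV} and Sturm \cite{Sturm} expresses a lower Ricci bound and an upper dimension bound through the convexity of an entropy along Wasserstein geodesics. It makes sense on any metric-measure space, and a basic question is what such a space looks like at small scales. For limits of Riemannian manifolds this was answered by Cheeger and Colding \cite{CC}. Mondino and Naber \cite{MN} extended the answer to $\RCD(K,N)$ spaces, the $\CD(K,N)$ spaces whose Sobolev space $W^{1,2}$ is Hilbert: they are rectifiable, with a unique Euclidean tangent cone at almost every point. Their dimension is moreover constant, by Bru\`e and Semola \cite{BS}.

These proofs use both defining properties exactly. A linear Laplacian and an exact convexity inequality give estimates whose errors can be summed over all scales. Without the first property, rectifiability is a central open problem of the theory. It is known for $\CD(K,N)$ spaces which have unique tangent cones and a positive finite density in some dimension, by Magnabosco--Mondino--Rossi \cite{MMR} and Magnabosco--Rossi \cite{MR}, who build on \cite{LD,Bate}. It is also known for non-collapsed spaces, by Li \cite{Li}, and under additional convexity assumptions on the distance \cite{FT,HY}.

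The second property was relaxed by E.~Milman \cite{Milman}. His Quasi Curvature-Dimension condition $\QCD(Q,K,N)$ allows a loss of a factor $Q\ge1$ in the convexity inequality, at every scale. Using interpolation inequalities such as those of Barilari--Rizzi \cite{BR}, he showed that many sub-Riemannian spaces satisfy it. For instance, the first Heisenberg group is a $\QCD(4,0,5)$ space. He also proposed to study the infinitesimally Hilbertian $\QCD$ spaces in analogy with $\RCD$ spaces. This class contains rectifiable and non-rectifiable spaces, and it is natural to ask whether non-rectifiable ones occur with $Q$ arbitrarily close to $1$.

We address the two relaxations together, and show the following:
\begin{itemize}
\item Rectifiability holds in a full neighborhood of the $\RCD$ class. Both the convexity inequality and the parallelogram law may fail by a fixed small factor at all points and scales.
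\item For any value of $Q$, the Measure Contraction Property $\MCP(K,N)$ and ellipticity of the norms force the squared distance to have mixed second derivatives.
\end{itemize}

A $\CD(K,N)$ or $\QCD(Q,K,N)$ space carries Cheeger's measurable cotangent bundle, whose fibers $T^*_xX$ are finite-dimensional normed spaces. The first result reads as follows.

\begin{theorem}\label{thm:intro}
For every $N\in(1,\infty)$ there is $\eps=\eps(N)>0$ with the following property. Let $K\in\R$, and let $(X,\d,\mm)$ satisfy either $\CD(K,N)$, or $\QCD(Q,K,N)$ with $Q<1+\eps$. Let $E$ be the set of points $x$ for which $T_x^*X$ is within Banach--Mazur distance $1+\eps$ of a Euclidean space. Then:
\begin{itemize}
\item Up to an $\mm$-null set, $E$ is a countable union of bi-Lipschitz images of subsets of $\R^k$, $k\le N$, on each of which $\mm\ll\mathcal H^k$.
\item At $\mm$-a.e.\ $x\in E$ the tangent cone is unique and equals the normed space $T_xX$.
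\end{itemize}
In particular, every infinitesimally Hilbertian $\QCD(Q,K,N)$ space with $Q<1+\eps$ is rectifiable, with Euclidean tangent cones almost everywhere.
\end{theorem}

To our knowledge this is the first structure theorem for $\QCD$ spaces with $Q>1$. It also appears to be new for $Q=1$, where it covers an open set of norms in each dimension, including polyhedral ones, and allows collapsing and branching. We do not know how to obtain summable errors in this setting, and the proof does not need them. Instead, we compare two integers: the dimension of the cotangent fiber, and the dimension which the space exhibits at one suitable scale.

The result has two limitations. The constant $\eps(N)$ comes from a compactness argument, so it is not explicit and it depends on $N$. Also, we do not settle the rectifiability problem for arbitrary norms, nor do we decide whether the true threshold for Hilbertian spaces is $Q=4$.

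Section \ref{sec:results} contains the definitions and precise statements, and Section \ref{sec:prelim} the background we use. In Section \ref{sec:limits} we study sequences of spaces whose defects tend to zero. Rectifiability is proved in Section \ref{sec:rect} and the second-order estimate in Section \ref{sec:second}. Section \ref{sec:conclude} lists some questions.

\section{Statement of the results}\label{sec:results}

Throughout, $(X,\d)$ is a proper geodesic space with more than one point, and $\mm$ is a Radon measure of full support. We write $|\nabla f|(x):=\limsup_{y\to x}|f(y)-f(x)|/\d(x,y)$, and $\avg_B$ for the $\mm$-average over $B$.

\subsection{A weak form of the $\QCD$ condition}

A space is called \emph{Monge} in \cite{Milman} if an absolutely continuous $\mu_0$ and an arbitrary $\mu_1$ are always joined by a unique optimal dynamical plan $\nu$, induced by a map, whose marginals $\mu_t=\rho_t\mm$, $t<1$, are absolutely continuous. Such a space satisfies $\QCD(Q,K,N)$ if, for $\mu_0,\mu_1\ll\mm$ of bounded support, $t\in(0,1)$ and $\nu$-a.e.\ $\gamma$:
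\begin{equation}\label{eq:QCD}
\rho_t^{-\frac1N}(\gamma_t)\ge Q^{-\frac1N}\Big(\tau^{(1-t)}_{K,N}(\theta)\rho_0^{-\frac1N}(\gamma_0)+\tau^{(t)}_{K,N}(\theta)\rho_1^{-\frac1N}(\gamma_1)\Big),\qquad \theta=\d(\gamma_0,\gamma_1).
\end{equation}
Here $\tau^{(t)}_{K,N}$ are the usual distortion coefficients. We may always assume $K\le0$, in which case $\tau^{(t)}_{K,N}(\theta)^N=t\,(\sinh(ta\theta)/\sinh(a\theta))^{N-1}$ with $a=\sqrt{|K|/(N-1)}$. We only need the following local consequence, which also makes sense on branching spaces.

\begin{definition}
The space satisfies $\wQCD(Q,N)$ \emph{with radius $r_0>0$} if any two probability measures $\mu_0,\mu_1$ with bounded densities $\rho_0,\rho_1$, supported in a common ball of radius $r_0$, satisfy the following:
\begin{enumerate}
\item[(a)] Some $W_2$-geodesic joining them has densities $\|\rho_t\|_\infty\le Q\max(\|\rho_0\|_\infty,\|\rho_1\|_\infty)$.
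\item[(b)] Some $W_2$-geodesic joining them satisfies, for all $t\in[0,1]$ and $M\ge N$:
\[
S_M(\mu_t)\ge Q^{-\frac1M}\big((1-t)S_M(\mu_0)+tS_M(\mu_1)\big).
\]
\end{enumerate}
Here $S_M(\mu):=\int\rho^{1-1/M}d\mm$, where $\rho$ is the density of the absolutely continuous part of $\mu$.
\end{definition}

By Lemma \ref{lem:wQCD}, $\QCD(Q',K,N)$ implies $\wQCD(Q,N)$ for every $Q>Q'$, and $\CD(K,N)$ implies it for every $Q>1$.

\subsection{Rectifiability}

A $\wQCD$ space is locally doubling and supports a Poincar\'e inequality, so the normed spaces $(T^*_xX,|\cdot|)$ are defined for a.e.\ $x$ (see Section \ref{sec:prelim}). We denote their dimension by $k(x)$ and their von Neumann--Jordan constant by
\[
\kappa(x):=\sup_{(p,q)\neq(0,0)}\frac{|p+q|^2+|p-q|^2}{2|p|^2+2|q|^2}\in[1,2].
\]
Infinitesimal Hilbertianity means that $\kappa=1$ a.e. In general, $\kappa(x)$ is at most the square of the Banach--Mazur distance from $T_x^*X$ to Euclidean space. Theorem \ref{thm:intro} therefore follows from the next statement, after decreasing $\eps$.

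\begin{theorem}\label{thm:main}
For every $N\in(1,\infty)$ there is $\eps>0$ such that the following holds. Let $(X,\d,\mm)$ satisfy $\wQCD(1+\eps,N)$. Then the set $\{\kappa\le1+\eps\}$ is, up to a null set, a union of Borel sets $E_k$, $1\le k\le N$, such that:
\begin{enumerate}
\item At every $x\in E_k$, the only pointed measured Gromov--Hausdorff tangent is the $k$-dimensional normed space $T_xX$, with a multiple of Lebesgue measure.
\item For every $\eta>0$, $E_k$ is a countable union of Borel sets, each $(1+\eta)$-bi-Lipschitz equivalent to a subset of a $k$-dimensional normed space.
\item $\mm\llcorner_{E_k}\ll\mathcal H^k$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:limits}
Let $X$ be a pointed measured Gromov--Hausdorff limit of $\CD(K,N)$ spaces on which $\kappa\le1+\eps(N)$ a.e. Then the conclusions of Theorem \ref{thm:main} hold on a subset of $X$ of full measure.
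\end{corollary}

By \cite{Ohta}, this applies to limits of complete reversible Finsler manifolds with $\mathrm{Ric}_N\ge K$ whose unit balls are close enough to ellipsoids. No control on the derivatives of the norms is required, and the sequence may collapse.

\subsection{Second derivatives of the distance}

We say that $X$ is \emph{$\Lambda$-elliptic} if for a.e.\ $x$ and all $p,q\in T_x^*X$:
\begin{equation}\label{eq:ell}
\Lambda^{-1}|q|^2\le\tfrac12\big(|p+q|^2+|p-q|^2\big)-|p|^2\le\Lambda|q|^2 .
\end{equation}
Infinitesimally Hilbertian spaces are $1$-elliptic, and compact reversible Finsler manifolds are $\Lambda$-elliptic for some $\Lambda$. A Monge space satisfies $\MCP(K,N)$ if $\rho_t^{-1/N}(\gamma_t)\ge\tau_{K,N}^{(1-t)}(\theta)\rho_0^{-1/N}(\gamma_0)$ $\nu$-a.e., for $\mu_0\ll\mm$ and arbitrary $\mu_1$. Adding this inequality to its time reversal gives $\QCD(2^N,K,N)$. Set
\[
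c_y:=\tfrac12\d^2(\cdot,y),\qquad P(x,y):=dc_y(x)\in T_x^*X .
\]
Up to sign and duality, $P(x,y)$ is the initial velocity of the geodesic from $x$ to $y$.

\begin{theorem}\label{thm:BV}
Let $(X,\d,\mm)$ be a $\Lambda$-elliptic Monge space satisfying $\MCP(K,N)$, $N\in(1,\infty)$. For every ball $B$ there is $C<\infty$ such that for all small $r>0$:
\begin{equation}\label{eq:BV}
\int_B\int_B\ \avg_{y'\in B(y,r)}|P(x,y')-P(x,y)|\ d\mm(y)\,d\mm(x)\le Cr .
\end{equation}
Consequently, for a.e.\ $x$ the map $P(x,\cdot):X\to T_x^*X$ is locally of bounded variation. It is Lipschitz on each of countably many sets covering almost all of $X$, and it is approximately differentiable at a.e.\ $y$.
\end{theorem}

The approximate differential is the mixed Hessian $d_yd_x\frac12\d^2(x,y)$. On a smooth manifold this object governs the Jacobi fields between $x$ and $y$. Here it exists without a Bochner inequality, and whether or not $X$ is rectifiable. Bounded variation cannot be improved to Sobolev regularity, since $P(x,\cdot)$ jumps across the cut locus already on a flat torus.

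\section{Preliminaries}\label{sec:prelim}

\subsection{Doubling and the Poincar\'e inequality}

\begin{lemma}\label{lem:wQCD}
A $\QCD(Q',K,N)$ space satisfies $\wQCD(Q,N)$ for all $Q>Q'$, and a $\CD(K,N)$ space satisfies $\wQCD(Q,N)$ for all $Q>1$.
\end{lemma}
\begin{proof}
Since $s\le\sinh s\le se^{s^2/6}$ for $s\geq 0$, we have $\tau^{(t)}_{K,M}(\theta)\ge t\,e^{-|K|\theta^2/(6M)}$. Hence if $r_0$ is small, \eqref{eq:QCD} gives
\[
\rho_t^{-1/N}(\gamma_t)\ge Q^{-1/N}\big((1-t)\rho_0^{-1/N}(\gamma_0)+t\rho_1^{-1/N}(\gamma_1)\big).
\]
This implies (a). Raising it to the power $N/M$, using concavity and integrating against $\nu$ yields (b). For $\CD(K,N)$ spaces, (b) follows from Sturm's definition and the same bound on $\tau$. Property (a) is Rajala's theorem \cite{Rajala2}, which provides a geodesic with $\|\rho_t\|_\infty\le e^{\sqrt{(N-1)|K|}D}\max_j\|\rho_j\|_\infty$, where $D$ is the diameter of the union of the supports.
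\end{proof}

Assume $\wQCD(Q,N)$, and let $r\le r_0/2$. Apply (b) to the uniform measures on $B(x,r)$ and $B(x,\eta)$. Then $\mu_{1-s}$ is supported in $\bar B(x,sr+2\eta)$, and Jensen's inequality bounds $S_N(\mu_{1-s})$ by the measure of this ball to the power $1/N$. Letting $\eta\to0$ gives
\begin{equation}\label{eq:BG}
\mm(B(x,sr))\ge Q^{-1}s^N\mm(B(x,r)),\qquad 0<s\le1 .
\end{equation}
Thus $\mm$ is doubling at small scales, and has no atoms. The same argument, applied to \eqref{eq:QCD} at all radii, shows that the support of any $\QCD$ space is proper. It is then geodesic by the Monge property, so our standing assumptions are no restriction.

Next, following \cite{Rajala1}, split $B=B(x,r)$ into two halves of equal measure on which a Lipschitz function $f$ lies respectively above and below its median $f_B$. Applying (a) to the uniform measures on these halves gives
\[
\int_B|f-f_B|\,d\mm\le 2Qr\int_{2B}|\nabla f|\,d\mm .
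\]

\subsection{The differentiable structure}

By Cheeger's theorem \cite{Cheeger}, almost all of $X$ is covered by countably many \emph{charts} $(U,\varphi)$. Here $U$ is Borel, $\varphi:X\to\R^k$ is Lipschitz, and every Lipschitz $f$ has at a.e.\ $x\in U$ a unique differential $df(x)\in T^*_xX\simeq(\R^k)^*$ such that
\[
f(y)-f(x)=\langle df(x),\varphi(y)-\varphi(x)\rangle+o(\d(x,y)).
\]
The norm on $T_x^*X$ is $|p|:=|\nabla(p\cdot\varphi)|(x)$, and $(T_xX,\|\cdot\|_x)$ denotes the dual space. One has $|df|=|\nabla f|$ a.e., and this is also the minimal weak upper gradient of $f$. We write $\En(f):=\int|df|^2d\mm$ for the Sobolev energy, which is lower semi-continuous in $L^2$.

A map $\psi:Y\to V$ is a \emph{submetry} if it sends each closed ball onto the closed ball of the same radius around the image of its center. A \emph{blow-up} of $\varphi$ at $x$ is a limit $\hat\varphi:(Y,\mm_Y)\to\R^k$ of the maps $(\varphi-\varphi(x))/s_j$ on the spaces $(X,\d/s_j,\mm/\mm(B(x,s_j)),x)$, with $s_j\to0$. We use the following two results.

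\begin{theorem}[Cheeger--Kleiner--Schioppa \cite{CKS}]\label{thm:CKS}
For a.e.\ $x\in U$, every blow-up $\hat\varphi:Y\to(T_xX,\|\cdot\|_x)$ is a submetry. Moreover, for each unit vector $v$, the measure $\mm_Y$ is a superposition of arclength measures on lines $\gamma:\R\to Y$ with $(\hat\varphi\circ\gamma)'\equiv v$.
\end{theorem}

\begin{theorem}[De Philippis--Marchese--Rindler \cite{DMR}]\label{thm:DMR}
The measure $\varphi_\sharp(\mm\llcorner_U)$ is absolutely continuous with respect to Lebesgue measure on $\R^k$.
\end{theorem}

By Theorem \ref{thm:CKS}, the unit ball of $Y$ contains at least $cs^{-k}$ disjoint balls of radius $s$. Since $Y$ inherits \eqref{eq:BG}, we get $1\le k\le N$.

\subsection{Convergence and splitting}

Convergence of spaces always refers to the pointed measured Gromov--Hausdorff topology, realized inside a common proper space $W$. Sequences satisfying \eqref{eq:BG} uniformly, with $r_0\to\infty$ and unit balls of unit measure, are precompact.

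The following recovery property needs no curvature assumption. If $X_i\to Z$, $f\in W^{1,2}(Z)$ and $\eta>0$, then there is a compactly supported Lipschitz function $f^\eta$ on $W$ with
\begin{equation}\label{eq:recovery}
\|f^\eta-f\|_{L^2(Z)}\le\eta,\qquad \limsup_i\int_{X_i}|\nabla f^\eta|^2d\mm_i\le\En(f)+\eta .
\end{equation}
Indeed, $f$ can be approximated in energy by Lipschitz functions, with the asymptotic Lipschitz constant in place of the gradient \cite{AGS2}. These extend to $W$ with the same asymptotic Lipschitz constant on $Z$ \cite{DGP}, and this constant is upper semi-continuous.

Finally, we use Gigli's splitting theorem \cite{Gigli}. An $\RCD(0,N)$ space containing a line is isomorphic to a product $\R\times Z'$, with the line of the form $\R\times\{z'\}$. The factor $Z'$ is $\RCD(0,N-1)$ if $N\ge2$, and a point if $N<2$. Tangents of $\RCD(0,N)$ spaces are again $\RCD(0,N)$ \cite{GMS}.

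\section{Limits of spaces with vanishing defects}\label{sec:limits}

Call a sequence $(X_i,\d_i,\mm_i,x_i)$ \emph{admissible} if it converges to a space $(Z,\d,\mm,z)$ and the following hold:
\begin{itemize}
\item $\mm_i(B(x_i,1))=1$, and $X_i$ satisfies $\wQCD(Q_i,N)$ with radius $r_i$, where $Q_i\to1$ and $r_i\to\infty$.
\item There are $\kappa_i\to1$ such that $\mm_i(\{\kappa>\kappa_i\}\cap B(x_i,R))\to0$ for every $R$.
\end{itemize}
We fix such a sequence for this section. By the second condition, uniformly Lipschitz functions $f_i,g_i$ on $X_i$ satisfy, for every $R$:
\begin{equation}\label{eq:par}
\int_{B(x_i,R)}\big(|\nabla(f_i+g_i)|^2+|\nabla(f_i-g_i)|^2\big)d\mm_i\le2\int_{B(x_i,R)}\big(|\nabla f_i|^2+|\nabla g_i|^2\big)d\mm_i+o(1).
\end{equation}

We repeatedly use one approximation. Let $\mu=\rho\mm$ be a finite measure on $Z$ of bounded support. Approximate $\rho$ in $L^1(\mm)$ by non-negative functions in $C_c(W)$, multiply these by $\mm_i$, correct the mass and pass to a diagonal sequence. This produces measures $\mu^i=\rho^i\mm_i\rightharpoonup\mu$ with the same mass, bounded densities and uniformly bounded supports, such that
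\begin{equation}\label{eq:approx}
\limsup_i\|\rho^i\|_\infty\le\|\rho\|_\infty,\qquad S_M(\mu^i)\to S_M(\mu)\quad\forall M\geq N .
\end{equation}

\begin{lemma}\label{lem:CD}
$Z$ satisfies $\CD(0,N)$.
\end{lemma}
\begin{proof}
Given $\mu_0,\mu_1\ll\mm$ of bounded support, join their approximations by the geodesics of (b). A subsequence converges to a $W_2$-geodesic $(\mu_t)$ in $Z$. The functional $S_M$ is upper semi-continuous under joint weak convergence of the measure and the reference measure \cite{LV,Sturm}. As $Q_i\to1$, we get $S_M(\mu_t)\ge(1-t)S_M(\mu_0)+tS_M(\mu_1)$. Unbounded supports follow by truncation.
\end{proof}

\subsection{Lower semi-continuity of the energy}

Along a sequence of $\CD$ spaces, the energy is lower semi-continuous by \cite{GMS}. That proof differentiates the convexity inequality at $t=0$, which is impossible when $Q_i>1$. We use the density bound (a) instead. This idea is taken from Nobili--Renzi--Vitillaro \cite{NRV}; see also \cite{ANRV}.

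For measures of equal finite mass, $W_2^2$ denotes the least quadratic cost, without normalization.

\begin{lemma}\label{lem:transport}
Let $F_i$ be uniformly Lipschitz functions on $X_i$ converging locally uniformly to $F$. Let $\mu_0,\mu_1\le L\mm$ be measures on $Z$ of equal mass and bounded support. Then
\begin{equation}\label{eq:transport}
\Big|\int F\,d\mu_1-\int F\,d\mu_0\Big|^2\le L\,W_2^2(\mu_0,\mu_1)\,\liminf_i\int_{X_i}|\nabla F_i|^2d\mm_i .
\end{equation}
If every optimal dynamical plan from $\mu_0$ to $\mu_1$ is concentrated on curves in $B(z,R')$ with $R'<R$, the last integral may be restricted to $B(x_i,R)$.
\end{lemma}
\begin{proof}
Let $\nu_i$ be optimal dynamical plans between $\mu_0^i$ and $\mu_1^i$ as in (a). Their marginals are at most $(L+o(1))\mm_i$, by \eqref{eq:approx}. Since $|\nabla F_i|$ is an upper gradient,
\begin{align*}
\Big|\int F_i\,d(\mu^i_1-\mu_0^i)\Big|&\le\int\!\!\int_0^1|\nabla F_i|(\gamma_t)\,|\dot\gamma|\,dt\,d\nu_i\\
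&\le\Big((L+o(1))\int|\nabla F_i|^2d\mm_i\Big)^{1/2}W_2(\mu^i_0,\mu^i_1).
\end{align*}
Letting $i\to\infty$ gives \eqref{eq:transport}. Limit points of $\nu_i$ are optimal dynamical plans. So under the additional assumption, the curves leaving $B(x_i,R)$ have $\nu_i$-measure $o(1)$, and contribute $o(1)$ to the middle term.
\end{proof}

\begin{lemma}\label{lem:lsc}
Let $f$ be a compactly supported Lipschitz function on $W$. Then $\En(f|_Z)\le\liminf_i\int_{X_i}|\nabla f|^2d\mm_i$.
\end{lemma}
\begin{proof}
Let $A$ denote the right-hand side, let $0<\sigma<1/\|f\|_\infty$, and put $\delta:=\sigma\|f\|_\infty$. Choose a closed ball $B\subset Z$ whose interior contains the support of $f|_Z$. On the compact space $(B,\d,\mm)$, let $\rho_t$ be the $L^2$ gradient flow of the Cheeger energy starting at $\rho_0=1+\sigma f$. Set
\[
I(\rho):=\int_B\frac{|d\rho|^2}{\rho}\,d\mm,\qquad D(t):=\int_0^tI(\rho_s)\,ds .
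\]
We use the following facts from \cite{AGS1}, which require no Hilbertian assumption. The flow preserves mass and the bounds $1-\delta\le\rho_t\le1+\delta$. The entropy $\int\rho_t\log\rho_t$ decreases by exactly $D(t)$ on $[0,t]$. By Kuwada's lemma, $W_2^2(\rho_0\mm,\rho_t\mm)\le tD(t)$.

Apply the convexity of $s\log s$, and then Lemma \ref{lem:transport} with $F_i=\log(1+\sigma f)$:
\[
D(t)\le\int_B(\rho_0-\rho_t)\log\rho_0\,d\mm\le\Big(\frac{(1+\delta)\sigma^2A}{(1-\delta)^2}\Big)^{1/2}\big(tD(t)\big)^{1/2}.
\]
Thus $D(t)/t\le(1+\delta)(1-\delta)^{-2}\sigma^2A$. As $I$ is lower semi-continuous, letting $t\to0$ gives the same bound for $I(\rho_0)$. By locality of the weak gradient, $I(\rho_0)\ge\sigma^2\En(f|_Z)/(1+\delta)$. Divide by $\sigma^2$ and let $\sigma\to0$.
\end{proof}

\begin{proposition}\label{prop:RCD}
$Z$ is an $\RCD(0,N)$ space.
\end{proposition}
\begin{proof}
Given $f,g\in W^{1,2}(Z)$, take $f^\eta,g^\eta$ as in \eqref{eq:recovery}. By Lemma \ref{lem:lsc} and \eqref{eq:par},
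\[
\En(f^\eta+g^\eta)+\En(f^\eta-g^\eta)\le2\En(f)+2\En(g)+4\eta .
\]
Letting $\eta\to0$ gives $\En(f+g)+\En(f-g)\le2\En(f)+2\En(g)$. Applied to the pair $f+g$, $f-g$, this also gives the reverse inequality. Hence $\En$ is quadratic, and we conclude by Lemma \ref{lem:CD}.
\end{proof}

\subsection{Lower semi-continuity of the dimension}

The next proposition passes from the geometry at one scale to the cotangent fibers. For $\RCD$ spaces, compare with \cite{Kit}.

\begin{proposition}\label{prop:rank}
If $Z$ is the Euclidean space $\R^n$ with a multiple of Lebesgue measure, then
\[
\mm_i\big(\{x\in B(x_i,1):k(x)\ge n\}\big)\to1 .
\]
\end{proposition}
\begin{proof}
Write $B_i=B(x_i,1)$, and consider uniformly Lipschitz sequences $\ell_i$ converging locally uniformly to a linear function $\ell(x)=b\cdot x$. We claim that
\begin{equation}\label{eq:linear}
\liminf_i\int_{B_i}|\nabla\ell_i|^2d\mm_i\ge|b|^2 .
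\end{equation}
For $b\ne0$, let $\mu_0$ be the restriction of $\mm$ to $B(0,1-3h)$ and $\mu_1$ its translate by $hb/|b|$. The translation is the only optimal plan between them. The localized form of Lemma \ref{lem:transport} then gives \eqref{eq:linear} with an extra factor $(1-3h)^n$, and we let $h\to0$.

Call $(\ell_i)$ \emph{tight} if the integrals in \eqref{eq:linear} converge to $|b|^2$. Tight sequences form a vector space. Indeed, let $(\ell_i)$ and $(\ell_i')$ be tight. By \eqref{eq:par}, the energies of $\ell_i+\ell_i'$ and $\ell_i-\ell'_i$ on $B_i$ add up to at most $|b+b'|^2+|b-b'|^2+o(1)$. Each of them obeys \eqref{eq:linear}, so both converge to their lower bounds.

For a unit vector $e$, extend $x\mapsto e\cdot x$ to a $1$-Lipschitz function $w^e$ on $W$. Its restrictions to $X_i$ satisfy $|\nabla w^e|\le1$. By \eqref{eq:linear} they form a tight sequence, and $\int_{B_i}(1-|\nabla w^e|^2)\,d\mm_i\to0$.

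Let $w^1,\dots,w^n$ be the functions corresponding to the standard basis. For each unit vector $e$, the restrictions of $w^e-\sum_je_jw^j$ form a tight sequence with limit $0$, so their energies on $B_i$ tend to $0$. It follows that
\[
\Big|\sum_{j=1}^ne_j\,dw^j\Big|\longrightarrow1\quad\text{in measure on }B_i .
\]
Apply this to all $e$ in a finite $\frac1{4\sqrt n}$-net of the unit sphere. Outside a set of measure $o(1)$, the linear map $e\mapsto\sum_je_j\,dw^j(x)\in T^*_xX_i$ has values of norm at least $3/4$ on the net. This map is $\sqrt n$-Lipschitz, so its values have norm at least $1/2$ on the whole sphere. It is therefore injective, and $k(x)\ge n$.
\end{proof}

\section{Rectifiability}\label{sec:rect}

\subsection{Submetries of the limit}

The following lemma is based on the iterated blow-up argument of Gigli--Mondino--Rajala \cite{GMR}.

\begin{lemma}\label{lem:extra}
Let $Z$ be an $\RCD(0,N)$ space and $\psi:Z\to\R^k$ a non-injective submetry onto Euclidean space. Then some iterated tangent of $Z$ is $\R^n$ with a multiple of Lebesgue measure, for some $n>k$.
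\end{lemma}
\begin{proof}
Assume $\psi(z)=0$. For each $R$, join $z$ by geodesics of length $R$ to preimages of $\pm Re_1$. Their concatenation is minimizing because $\psi$ is $1$-Lipschitz. Letting $R\to\infty$ gives a line $\gamma$ with $\psi_1(\gamma_t)=t$, so $Z=\R\times Z_1$. We have
\[
t-\d(x,\gamma_t)\le\psi_1(x)\le\d(x,\gamma_{-t})-t ,
\]
and as $t\to\infty$ both sides converge to the $\R$-coordinate of $x$. So $\psi_1$ is this coordinate. Since $\psi$ is $1$-Lipschitz, $(\psi_2,\dots,\psi_k)$ is constant along the $\R$-factor, and it defines a submetry $Z_1\to\R^{k-1}$. By induction, $Z=\R^k\times Z'$ and $\psi$ is the projection.

As $\psi$ is not injective, $Z'$ contains a non-constant geodesic. A tangent of $Z'$ at its midpoint contains a line, so the corresponding tangent of $Z$ splits as $\R^{k+1}\times Z''$. Repeat until the last factor is a point. This takes at most $N$ steps.
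\end{proof}

\subsection{Blow-ups of charts are injective}

Given $\eps$, call a point $x$ of a chart $(U,\varphi)$ \emph{good} if $\kappa(x)\le1+\eps$, $x$ is a density point of $U\cap\{\kappa\le1+\eps\}$, and the conclusion of Theorem \ref{thm:CKS} holds at $x$. Almost every point of $\{\kappa\le1+\eps\}$ is good for some chart.

\begin{proposition}\label{prop:inj}
There is $\eps=\eps(N)>0$ such that in any $\wQCD(1+\eps,N)$ space, every blow-up of a chart at a good point is injective.
\end{proposition}
\begin{proof}
Suppose not. Then there are $\eps_i\to0$, spaces $X_i'$ satisfying $\wQCD(1+\eps_i,N)$, and good points $x_i'$ in charts $(U_i,\varphi_i)$ with non-injective blow-ups $\hat\varphi_i:Y_i\to T_{x_i'}X_i'$. We may assume that all these charts have the same dimension $k\le N$.

Choose $y_i\ne y_i'$ with $\hat\varphi_i(y_i)=\hat\varphi_i(y_i')$. Move the base point of $Y_i$ to $y_i$, translate $\hat\varphi_i$ so that it vanishes there, and rescale so that $\d(y_i,y_i')=1$. Identify $T_{x_i'}X_i'$ with $\R^k$, placing its unit ball in John position. A subsequence of these norms converges. The dual of the limit has von Neumann--Jordan constant $1$, so the limit norm is Euclidean. Passing to a further subsequence, $(Y_i,y_i)$ converges to a space $(Z,z)$, and $\hat\varphi_i$ converges to a submetry $\psi:Z\to\R^k$ onto Euclidean space. This submetry identifies two points at distance $1$.

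For fixed $i$, $(Y_i,y_i)$ is a limit of rescalings of $X_i'$. Their scales tend to zero, and their base points stay at bounded rescaled distance from the density point $x_i'$. We may thus choose one of these rescalings $(X_i,\d_i,\mm_i,x_i)$, normalized by $\mm_i(B(x_i,1))=1$, so that $X_i\to Z$, the radius in $\wQCD$ tends to infinity, and
\begin{equation}\label{eq:dense}
\mm_i\big(B(x_i,i)\setminus(U_i\cap\{\kappa\le1+\eps_i\})\big)\le1/i .
\end{equation}
This sequence is admissible. By Proposition \ref{prop:RCD}, $Z$ is $\RCD(0,N)$. By Lemma \ref{lem:extra}, $\R^n$ is a limit of pointed rescalings $Z_l$ of $Z$, for some $n>k$.

For each fixed $l$, the corresponding rescalings of $X_i$ converge to $Z_l$. By \eqref{eq:dense}, on every ball of fixed radius in these rescalings, the relative measure of the complement of $U_i\cap\{\kappa\le1+\eps_i\}$ tends to $0$ as $i\to\infty$. Choosing $i=i(l)$ large enough, we obtain an admissible sequence converging to $\R^n$. In this sequence $k(x)=k$ on a part of the unit ball whose measure tends to $1$. Since $k<n$, this contradicts Proposition \ref{prop:rank}.
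\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\eps$ from Proposition \ref{prop:inj}, and let $E_k$ be a Borel set of full measure in the set of good points of $k$-dimensional charts. Let $x\in E_k$. Every tangent at $x$ carries a blow-up of $\varphi$, by the Arzel\`a--Ascoli theorem. An injective submetry is an isometry, so the tangent is $T_xX$. By the second part of Theorem \ref{thm:CKS} its measure is translation invariant. This proves (1).

Since all blow-ups at $x$ are isometries,
\[
\lim_{y\to x}\frac{\|\varphi(y)-\varphi(x)\|_x}{\d(x,y)}=1 .
\]
Fix $\eta>0$ and a countable dense family of norms on $\R^k$. For a norm $\|\cdot\|$ in this family and $j\in\mathbb N$, consider the set of $x\in E_k\cap U$ such that
\[
(1+\eta)^{-1}\d(x,y)\le\|\varphi(y)-\varphi(x)\|\le(1+\eta)\d(x,y)\qquad\forall y\in B(x,1/j).
\]
These sets are Borel and cover the good points of the chart. On any subset of one of them of diameter less than $1/j$, $\varphi$ is $(1+\eta)$-bi-Lipschitz. This proves (2).

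Finally, $\varphi$ maps $\mathcal H^k$-null sets to Lebesgue-null sets, so (3) follows from Theorem \ref{thm:DMR}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:limits}]
The limit is a $\CD(K,N)$ space, and the energies converge in the sense of Mosco \cite{GMS}. As in Proposition \ref{prop:RCD}, it follows that on $X$:
\[
\En(f+g)+\En(f-g)\le2(1+\eps)\big(\En(f)+\En(g)\big).
\]
Let $f,g,\chi$ be Lipschitz, with $\chi$ compactly supported, and let $s_j(t):=\operatorname{dist}(t,\frac1j\mathbb Z)$. Apply the last inequality to $\chi s_j(f)$ and $\chi s_j(g)$. Their differentials are $\pm\chi\,df+O(1/j)$ and $\pm\chi\,dg+O(1/j)$ a.e., and $|p+q|^2+|p-q|^2$ does not depend on the signs of $p$ and $q$. Letting $j\to\infty$ gives the same inequality with weight $\chi^2$. Varying $\chi$, and taking for $f,g$ rational combinations of the chart coordinates, we get $\kappa\le1+\eps$ a.e. Theorem \ref{thm:main} now applies.
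\end{proof}

\section{Second derivatives on $\MCP$ spaces}\label{sec:second}

In this section $X$ satisfies the assumptions of Theorem \ref{thm:BV}. We fix a large ball containing all the points under consideration. The constants $C$ may depend on this ball and on $X$, but not on the points or on $r$.

\subsection{Laplacian comparison}

Let $H(p):=|p|^2/2$ on $T^*_xX$. By \eqref{eq:ell}, $H$ is continuously differentiable, and
\[
(2\Lambda)^{-1}|q|^2\le H(p+q)-H(p)-\langle q,DH(p)\rangle\le\Lambda|q|^2/2 .
\]
Put $\grad f:=DH(df)$. The last bounds and convexity give
\begin{equation}\label{eq:mono}
\begin{gathered}
\langle df-dg,\grad f-\grad g\rangle\ge\Lambda^{-1}|df-dg|^2,\\
\|\grad f-\grad g\|\le2\Lambda|df-dg| .
\end{gathered}
\end{equation}
Define the distribution $\Delta f$ by $\Delta f(\chi):=-\int\langle d\chi,\grad f\rangle\,d\mm$, for compactly supported Lipschitz $\chi$. The operator $\Delta$ is homogeneous, but in general not linear. The next lemma is the usual Laplacian comparison, as in \cite{Gigli2}.

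\begin{lemma}\label{lem:Lap}
For every $o\in X$, $\mu_o:=N(1+a\,\d(\cdot,o))\mm-\Delta c_o$ is a non-negative Radon measure. Its mass on a bounded set is bounded, locally uniformly in $o$.
\end{lemma}
\begin{proof}
Let $\chi\ge0$. Let $\nu$ be the optimal dynamical plan from the uniform measure on a ball containing the support of $\chi$ to $\delta_o$. Since $s\coth s\le1+s$, we have $\tau^{(1-t)}_{K,N}(\theta)^N\ge(1-t)^{N(1+a\theta)}$. Hence $\MCP(K,N)$ gives
\begin{equation}\label{eq:contract}
\int\chi(\gamma_t)(1-t)^{N(1+a\theta)}d\nu\le\int\chi(\gamma_0)\,d\nu,\qquad\theta=\d(\gamma_0,o).
\end{equation}
For $\nu$-a.e.\ $\gamma$, both $\chi$ and $c_o$ are differentiable at $\gamma_0$. Any limit point $v$ of $(\varphi(\gamma_t)-\varphi(\gamma_0))/t$ as $t\to0$ satisfies $\|v\|\le\theta=|dc_o|$ and $\langle dc_o,v\rangle=-\theta^2$. Since $H$ is differentiable, this forces $v=-\grad c_o$. Differentiating \eqref{eq:contract} at $t=0$ therefore gives $\mu_o(\chi)\ge0$. The bound on the mass follows by testing with a cutoff function.
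\end{proof}

\subsection{A potential estimate}

Fix a sufficiently large structural constant $\lambda$. For a Radon measure $\mu\ge0$ set
\[
I_r\mu(y):=\int_0^{2\lambda r}\frac{s\,\mu(B(y,s))}{\mm(B(y,s))}\,ds .
\]
By Fubini's theorem and doubling, for any ball $B(x_0,R)$ and small $r$:
\begin{equation}\label{eq:Fub}
\int_{B(x_0,R)}I_r\mu\,d\mm\le Cr^2\mu(B(x_0,R+1)).
\end{equation}

\begin{lemma}\label{lem:pot}
Let $o,o'\in X$ and $b\in\R$, and suppose that $h:=2c_o-c_{o'}+b$ is non-negative. Then for all $y$ and all small $r$:
\[
\avg_{B(y,r)}\big(h+r|dh|\big)\le C\big(h(y)+r^2+I_r\mu_{o'}(y)\big).
\]
\end{lemma}
\begin{proof}
We first show that $h$ satisfies a linear inequality. Let $q:=dh$ and $V:=\grad(2c_o)-\grad c_{o'}$. Let $|\cdot|_0$ be the measurable field of John Euclidean norms on $T^*X$. Where $q\ne0$, define a quadratic form by
\[
A(p,p):=\frac{\langle p,V\rangle^2}{\langle q,V\rangle}+\Big|p-\frac{\langle p,V\rangle}{\langle q,V\rangle}\,q\Big|_0^2 ,
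\]
and where $q=0$ put $A(p,p):=|p|_0^2$. Then $A(dh,p)=\langle p,V\rangle$. By \eqref{eq:mono}, $A(p,p)$ is comparable to $|p|^2$, with constants depending only on $\Lambda$ and $N$. Lemma \ref{lem:Lap} gives
\[
\dv(A\,dh)=2\Delta c_o-\Delta c_{o'}\le\mu:=C\mm+\mu_{o'} .
\]

The Dirichlet form $\int A(du,du)\,d\mm$ is comparable to $\En$, so it satisfies a Poincar\'e inequality. We use three standard facts about such forms on the ball $\Omega=B(y,\lambda r)$; see \cite{BM} and \cite[Chapter 8]{BB}. For some structural $\alpha>0$, every non-negative supersolution $u$ in $\Omega$ satisfies the weak Harnack and Caccioppoli inequalities
\begin{gather*}
\Big(\avg_{B(y,2r)}u^{1+\alpha}\Big)^{\frac1{1+\alpha}}\le C\operatorname*{ess\,inf}_{B(y,r)}u,\\
\avg_{B(y,r)}|du|^2u^{-1-\alpha}\le Cr^{-2}\avg_{B(y,2r)}u^{1-\alpha}.
\end{gather*}
Moreover, the Green function of $\Omega$ satisfies
\[
G(y,x)\le C\int_{\d(y,x)}^{2\lambda r}\frac{s\,ds}{\mm(B(y,s))}.
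\]
The first two facts and the Cauchy--Schwarz inequality yield
\begin{equation}\label{eq:super}
\avg_{B(y,r)}(u+r|du|)\le C\operatorname*{ess\,inf}_{B(y,r)}u .
\end{equation}

The measure $\mu$ is the sum of a locally bounded function and the divergence of a locally bounded vector field. So its Green potential $w\ge0$ belongs to $W_0^{1,2}(\Omega)$, and $-\dv(A\,dw)=\mu$. Both $w$ and $h+w$ are non-negative supersolutions. The essential lower limit of $w$ at $y$ is $\int G(y,\cdot)\,d\mu\le CI_r\mu(y)$. As $h$ is continuous and non-negative, the essential infima of both functions on $B(y,r)$ are at most $h(y)+C(r^2+I_r\mu_{o'}(y))$. Apply \eqref{eq:super} to each of them, and use $|dh|\le|d(h+w)|+|dw|$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:BV}}

The idea is to apply Lemma \ref{lem:pot} successively in the two variables of a function which vanishes at $(x,y)$. Averaged estimates of such excess functions in one variable go back to Colding and Naber \cite{CN}.

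Fix $x,y$, and let $z$ be a midpoint between them. Define
\[
U(x',y'):=\d^2(x',z)+\d^2(z,y')-\tfrac12\d^2(x',y') .
\]
By the triangle inequality $U\ge0$, and $U(x,y)=0$. In each variable separately, $U$ has the form treated in Lemma \ref{lem:pot}. Applying the lemma to $U(x,\cdot)$ gives
\begin{equation}\label{eq:first}
\avg_{y'\in B(y,r)}U(x,y')\le C\big(r^2+I_r\mu_x(y)\big).
\end{equation}
Applying it to $U(\cdot,y')$, for any $y'\in B(y,r)$, gives
\begin{equation}\label{eq:second}
r\avg_{x'\in B(x,r)}|d_{x'}U(x',y')|\le C\big(U(x,y')+r^2+I_r\mu_{y'}(x)\big).
\end{equation}
The terms involving $z$ cancel in the identity
\[
P(x',y')-P(x',y)=d_{x'}U(x',y)-d_{x'}U(x',y') .
\]
Use \eqref{eq:second} for $y'$ and for $y$, average over $y'$, and insert \eqref{eq:first}. We obtain
\begin{multline*}
r\avg_{y'\in B(y,r)}\ \avg_{x'\in B(x,r)}|P(x',y')-P(x',y)|\\
\le C\Big(r^2+I_r\mu_x(y)+I_r\mu_y(x)+\avg_{y'\in B(y,r)}I_r\mu_{y'}(x)\Big).
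\end{multline*}
The midpoint no longer appears. Integrate over $(x,y)\in2B\times B$. By \eqref{eq:Fub} and Lemma \ref{lem:Lap}, the right-hand side integrates to at most $Cr^2$. By doubling, $\int_{2B}\avg_{B(x,r)}F\,d\mm(x)\ge C^{-1}\int_BF\,d\mm$ for every $F\ge0$ and small $r$. This proves \eqref{eq:BV}.

By Fatou's lemma, for a.e.\ $x$ there is a sequence $r_j\to0$ along which
\[
\frac1{r_j}\int_B\ \avg_{y'\in B(y,r_j)}|P(x,y')-P(x,y)|\,d\mm(y)
\]
stays bounded. Average $P(x,\cdot)$ using a Lipschitz partition of unity at scale $r_j/10$. This gives Lipschitz maps converging to $P(x,\cdot)$ in $L^1_{loc}$, whose gradients are bounded in $L^1(\frac12B)$. So $P(x,\cdot)$ has bounded variation there, in the sense of \cite{Miranda}.

Let $\mathcal M$ be the restricted maximal function of its variation measure, which is finite a.e. The Poincar\'e inequality and the usual telescoping argument give, for nearby Lebesgue points $y,y'$:
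\[
|P(x,y)-P(x,y')|\le C\,\d(y,y')\big(\mathcal M(y)+\mathcal M(y')\big).
\]
Hence $P(x,\cdot)$ is locally Lipschitz on each set $\{\mathcal M\le j\}$ of Lebesgue points. Applying Cheeger's theorem to Lipschitz extensions gives approximate differentiability at almost every density point of these sets. Exhausting $X$ by balls completes the proof. \qed

\section{Concluding Remarks}\label{sec:conclude}

\subsection{The optimal threshold}

Let $Q_*(N)$ be the supremum of those $Q$ for which all infinitesimally Hilbertian $\QCD(Q,K,N)$ spaces are rectifiable. Theorem \ref{thm:intro} says that $Q_*(N)>1$, and the Heisenberg group gives $Q_*(N)\le4$ for $N\ge5$. On smooth sub-Riemannian manifolds, Juillet's construction \cite{Juillet} bounds $Q$ from below in terms of the geodesic dimension; see \cite[Section 7]{Milman}. It is tempting to guess that $Q_*(N)=4$ for all $N\ge5$, at least for spaces which also satisfy some $\MCP$ condition. We cannot even show that $\inf_NQ_*(N)>1$. Theorem \ref{thm:BV} supplies one ingredient for a synthetic version of Juillet's argument, namely the mixed Hessian, but not the full space of Jacobi fields.

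\subsection{Arbitrary norms}

The closeness of the norms to Euclidean ones is used to make the splitting theorem available in the limit. It is also used, through \eqref{eq:par}, to show that tight sequences form a vector space. We have no substitute for either step when the norms are arbitrary.

\subsection{Constancy of the dimension}

We do not claim that only one of the sets $E_k$ has positive measure. For general $\CD(K,N)$ spaces this is false, by an example of Magnabosco \cite{Mag} based on the $\ell^\infty$ norm. We do not know whether it holds under the assumptions of Theorem \ref{thm:main} when $\kappa\le1+\eps$ almost everywhere.

\begin{thebibliography}{99}\small
\bibitem{AGS1} L.~Ambrosio, N.~Gigli, G.~Savar\'e. Calculus and heat flow in metric measure spaces and applications to spaces with Ricci bounds from below. \emph{Invent. Math.} 195 (2014).
\bibitem{AGS2} L.~Ambrosio, N.~Gigli, G.~Savar\'e. Density of Lipschitz functions and equivalence of weak gradients in metric measure spaces. \emph{Rev. Mat. Iberoam.} 29 (2013).
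\bibitem{ANRV} L.~Ambrosio, F.~Nobili, F.~Renzi, F.~Vitillaro. Stability of local Riemannian Ricci curvature lower bounds. arXiv:2607.27008.
\bibitem{BR} D.~Barilari, L.~Rizzi. Sub-Riemannian interpolation inequalities. \emph{Invent. Math.} 215 (2019).
\bibitem{Bate} D.~Bate. Characterising rectifiable metric spaces using tangent spaces. \emph{Invent. Math.} 230 (2022).
\bibitem{BM} M.~Biroli, U.~Mosco. A Saint-Venant type principle for Dirichlet forms on discontinuous media. \emph{Ann. Mat. Pura Appl.} 169 (1995).
\bibitem{BB} A.~Bj\"orn, J.~Bj\"orn. \emph{Nonlinear Potential Theory on Metric Spaces}. EMS, 2011.
\bibitem{BS} E.~Bru\`e, D.~Semola. Constancy of the dimension for $\RCD(K,N)$ spaces via regularity of Lagrangian flows. \emph{Comm. Pure Appl. Math.} 73 (2020).
\bibitem{Cheeger} J.~Cheeger. Differentiability of Lipschitz functions on metric measure spaces. \emph{Geom. Funct. Anal.} 9 (1999).
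\bibitem{CC} J.~Cheeger, T.~H.~Colding. On the structure of spaces with Ricci curvature bounded below I--III. \emph{J. Differential Geom.} 46 (1997), 54 (2000).
\bibitem{CKS} J.~Cheeger, B.~Kleiner, A.~Schioppa. Infinitesimal structure of differentiability spaces, and metric differentiation. \emph{Anal. Geom. Metr. Spaces} 4 (2016).
\bibitem{CN} T.~H.~Colding, A.~Naber. Sharp H\"older continuity of tangent cones for spaces with a lower Ricci curvature bound and applications. \emph{Ann. of Math.} 176 (2012).
\bibitem{DMR} G.~De Philippis, A.~Marchese, F.~Rindler. On a conjecture of Cheeger. In \emph{Measure Theory in Non-Smooth Spaces}, De Gruyter, 2017.
\bibitem{DGP} S.~Di Marino, N.~Gigli, A.~Pratelli. Global Lipschitz extension preserving local constants. \emph{Rend. Lincei Mat. Appl.} 31 (2020).
\bibitem{FT} T.~Fujioka, K.~Tashiro. Busemann and MCP. arXiv:2602.05740.
\bibitem{Gigli} N.~Gigli. The splitting theorem in non-smooth context. arXiv:1302.5555.
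\bibitem{Gigli2} N.~Gigli. On the differential structure of metric measure spaces and applications. \emph{Mem. Amer. Math. Soc.} 236 (2015).
\bibitem{GMR} N.~Gigli, A.~Mondino, T.~Rajala. Euclidean spaces as weak tangents of infinitesimally Hilbertian metric measure spaces with Ricci curvature bounded below. \emph{J. Reine Angew. Math.} 705 (2015).
\bibitem{GMS} N.~Gigli, A.~Mondino, G.~Savar\'e. Convergence of pointed non-compact metric measure spaces and stability of Ricci curvature bounds and heat flows. \emph{Proc. Lond. Math. Soc.} 111 (2015).
\bibitem{HY} B.-X.~Han, L.~Yin. Weak quadruple comparison and structure theory beyond Alexandrov geometry. arXiv:2606.22777.
\bibitem{Juillet} N.~Juillet. Sub-Riemannian structures do not satisfy Riemannian Brunn--Minkowski inequalities. \emph{Rev. Mat. Iberoam.} 37 (2021).
\bibitem{Kit} Y.~Kitabeppu. A sufficient condition to a regular set being of positive measure on $\RCD$ spaces. \emph{Potential Anal.} 51 (2019).
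\bibitem{LD} E.~Le Donne. Metric spaces with unique tangents. \emph{Ann. Acad. Sci. Fenn. Math.} 36 (2011).
\bibitem{Li} S.~Li. The measure contraction property and rectifiability. arXiv:2610.39083.
\bibitem{LV} J.~Lott, C.~Villani. Ricci curvature for metric-measure spaces via optimal transport. \emph{Ann. of Math.} 169 (2009).
\bibitem{Mag} M.~Magnabosco. Example of an highly branching CD space. \emph{J. Geom. Anal.} 32 (2022).
\bibitem{MMR} M.~Magnabosco, A.~Mondino, T.~Rossi. On the rectifiability of $\CD(K,N)$ and $\MCP(K,N)$ spaces with unique tangents. arXiv:2505.01151.
\bibitem{MR} M.~Magnabosco, T.~Rossi. Sub-Finsler Carnot groups do not satisfy the curvature-dimension condition. arXiv:2612.07494.
\bibitem{Milman} E.~Milman. The quasi curvature-dimension condition with applications to sub-Riemannian manifolds. \emph{Comm. Pure Appl. Math.} 74 (2021).
\bibitem{Miranda} M.~Miranda Jr. Functions of bounded variation on ``good'' metric spaces. \emph{J. Math. Pures Appl.} 82 (2003).
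\bibitem{MN} A.~Mondino, A.~Naber. Structure theory of metric measure spaces with lower Ricci curvature bounds. \emph{J. Eur. Math. Soc.} 21 (2019).
\bibitem{NRV} F.~Nobili, F.~Renzi, F.~Vitillaro. Mosco-convergence of Cheeger energies on varying spaces satisfying curvature dimension conditions. Preprint, 2025.
\bibitem{Ohta} S.~Ohta. Finsler interpolation inequalities. \emph{Calc. Var. Partial Differential Equations} 36 (2009).
\bibitem{Rajala1} T.~Rajala. Local Poincar\'e inequalities from stable curvature conditions on metric spaces. \emph{Calc. Var. Partial Differential Equations} 44 (2012).
\bibitem{Rajala2} T.~Rajala. Interpolated measures with bounded density in metric spaces satisfying the curvature-dimension conditions of Sturm. \emph{J. Funct. Anal.} 263 (2012).
\bibitem{Sturm} K.-T.~Sturm. On the geometry of metric measure spaces I, II. \emph{Acta Math.} 196 (2006).
\end{thebibliography}
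\end{document}
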